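\documentclass[12pt, reqno, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Mod}{Mod}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\ol}[1]{\overline{#1}}

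\begin{document}
\title[Critical points of Arakelov invariants]{Finiteness of critical points of the Faltings and Zhang-Kawazumi invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Faltings' delta invariant, the Zhang-Kawazumi invariant, and all their nontrivial linear combinations have finitely many critical points on the moduli space of curves of any genus $g\geq 2$. The same holds after restriction to any semialgebraic submanifold. The proof applies the Ax-Schanuel theorem to the mixed Hodge structures on the fundamental groups of a punctured curve and of its complex conjugate.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
In 1984, Faltings \cite{F} attached to every compact Riemann surface of positive genus a real number $\delta$, the archimedean term in the arithmetic Noether formula. A second invariant $\varphi$ was found by Zhang \cite{Z} in the height of the Gross-Schoen cycle, and by Kawazumi \cite{Kaw} in the study of the Johnson homomorphisms. Much is known about these two functions on the moduli space $\mc{M}_g$, including lower bounds \cite{Wi1, Wi3}, second variation formulas \cite{Kaw, dJ}, and behaviour at the boundary \cite{dJS, Wi2}. In this paper, we study their critical points.

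The question belongs to the search for natural Morse functions on $\mc{M}_g$. Sarnak conjectured that $-\log\det\Delta$ is a Morse function, where $\Delta$ is the Laplacian of the hyperbolic metric, see \cite{Sa} and \cite[\S 1]{Che}. The invariant $\delta$ is the counterpart of this function for the Arakelov metric, where it equals $-6\log(\det\Delta/\mathrm{area})$ up to an additive constant \cite{We}. For functions built from lengths of geodesics, Morse properties were established by Schmutz Schaller \cite{Sch}, Akrout \cite{Ak} and Chen \cite{Che}. Less is known about the spectral and Arakelov-theoretic functions. Quasiplatonic curves are critical by symmetry, see \cite[\S 7]{Kal}, and Klein-Kokotov-Korotkin \cite{KKK} made a partly numerical study of the Bergman metric in genus two. To our knowledge, it was not known for any $g\geq 2$ whether the critical points of $\delta$ or of $\varphi$ are isolated. We show that they are finite in number in every genus.

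\subsection{Statement of results}\label{results}
We fix $g\geq 2$ and the following notation. Let $C$ be a compact Riemann surface of genus $g$. Let $\psi_1,\dots,\psi_g$ be holomorphic $1$-forms with $\frac{i}{2}\int_C\psi_j\wedge\ol{\psi}_k=\delta_{jk}$, and let $\mu:=\frac{i}{2g}\sum_j\psi_j\wedge\ol{\psi}_j$. The \textbf{Arakelov Green function} $g_C(\cdot,y)$ is characterized by
$$\partial\ol{\partial}g_C(\cdot,y)=\pi i\mu \ \text{ on } C\setminus\{y\},\qquad \int_C g_C(\cdot,y)\mu=0,$$
and the smoothness of $g_C(\cdot,y)-\log|z|$ near $y$, where $z$ is a coordinate centered at $y$. It is symmetric, and we extend it linearly to divisors. The \textbf{Arakelov metric} on $\Omega^1_C$ is given by $\log\|dz\|(y)=\lim_{x\to y}(\log|z(x)|-g_C(x,y))$. Its Chern form is $(2g-2)\mu$.

Let $\delta(C)$ be \textbf{Faltings' delta invariant}. The only property of it that we need is recalled in \eqref{Noether}. Choose smooth functions $u_{jk}$ on $C$ with
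\begin{equation}\label{ujk}
\partial\ol{\partial}u_{jk}=\psi_j\wedge\ol{\psi}_k+2i\delta_{jk}\mu .
\end{equation}
The \textbf{Zhang-Kawazumi invariant} is
$$\varphi(C):=\sum_{j,k} i\int_C\partial u_{jk}\wedge\ol{\partial u_{jk}}\geq 0.$$
The normalizations in \cite{Z} and \cite{Kaw} differ from this one by positive constant factors, which play no role here.

Let $a,b$ be real numbers, not both zero, and put
$$h:=a\delta+b\varphi.$$
Critical points on $\mc{M}_g$ are understood in the orbifold sense, i.e. on Teichm\"uller space modulo the mapping class group $\Mod_g$. Our main result is the following.

\begin{thm}\label{main}
The function $h$ has finitely many critical points on $\mc{M}_g$.
\end{thm}

We prove a stronger statement. Let $\mc{C}\to S$ be a family of smooth projective curves of genus $g$ over a smooth complex quasiprojective variety, and let $m:S\to\mc{M}_g$ be its moduli map. We regard $h$ as a function on $S$. Let $N$ be a \textbf{Nash submanifold} of $S$, i.e. a real analytic submanifold which is semialgebraic.

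\begin{thm}\label{main Nash}
The set of critical points of $h|_N$ has finite image under $m$.
\end{thm}

Theorem \ref{main} is the case where $N=S$ is the moduli space of curves with level $3$ structure. One may also take for $N$ the hyperelliptic locus in this space, or a locus of real curves. One-dimensional $N$ gives the following.

\begin{cor}
No level set of $h$ in $\mc{M}_g$ contains a semialgebraic set of positive dimension.
\end{cor}

\begin{remark}
By de Jong \cite{dJ}, the invariant $\beta$ of Hain-Reed \cite{HR} has the form $h$ up to an additive constant, so the theorems apply to it. We do not prove that the critical points are nondegenerate, and the method does not cover the determinant of the hyperbolic Laplacian.
\end{remark}

\subsection{Ideas of proof}
We first write $h$ in terms of periods. In Section \ref{pairs}, we define two rational functions of a pair of filtrations $(F,F')$. In Section \ref{invariants}, we evaluate them at $(F,\ol{F})$, where $F$ is the Hodge filtration on a truncated group algebra of $\pi_1(C\setminus\{y\},x)$. The values are constant multiples of $g_C(x,y)$ and $\varphi(C)$. It follows that $\delta$ is a sum of such functions, the logarithm of the absolute value of a unit, and a nonzero multiple of the logarithm of a Hodge norm.

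The link between Green functions and the real mixed Hodge structure on the fundamental group is due to Goncharov \cite{Go}, and our computation is a low degree instance of it in the normalization that we need. The connection used in it is a punctured version of Kawazumi's \cite{Kaw}. Related descriptions of Green functions as single-valued periods appear in \cite{BD} and \cite{BBM}.

If Theorem \ref{main Nash} fails, o-minimality provides an arc of critical points. Let $Z$ be its Zariski closure in $S\times\ol{S}$. Then $h$ extends to the period torsor over $Z$, and along the arc its derivatives in the horizontal directions vanish. In Section \ref{derivatives}, we show that the derivatives along the derived algebraic monodromy group of $Z$ must vanish too. This uses the Ax-Schanuel theorem for variations of mixed Hodge structures of Chiu \cite{Chi} and Gao-Klingler \cite{GK}, in the version for period torsors due to Bakker-Tsimerman \cite{BT}. There are then two cases (Section \ref{dichotomy}):
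\begin{enumerate}
\item We have $a\neq 0$. We find a commutator in the monodromy Lie algebra which fixes the Hodge filtration but changes the Hodge norm. This is a contradiction, see Section \ref{case 1}.
\item We have $a=0$. We show that $\varphi$ is bounded on $Z$ and that the Johnson class vanishes on $Z$. This produces a complete curve in $\mc{M}_g$ on which the Hodge bundle has degree zero, see Section \ref{case 2}.
\end{enumerate}
The facts about algebraic monodromy groups that we quote are stated in Appendix \ref{appendix}.

\section{Two functions on pairs of filtrations}\label{pairs}

Let $H$ be a $\QQ$-vector space of dimension $2g$ with a symplectic form $\langle\ ,\ \rangle$. Let $B:=\bigoplus_{n=0}^3H^{\otimes n}$ be the tensor algebra modulo terms of degree at least $4$. Let $\theta:=\sum_j[a_j,b_j]\in H^{\otimes 2}$, where $a_j,b_j$ is any symplectic basis. Denote by $\End_n(B)$ the space of linear maps raising degrees by $n$.

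Let $V$ be a $\QQ$-vector space with a filtration $W_\bullet$ and an identification $\Gr^WV=B$, where $H^{\otimes n}$ has weight $-n$. An element $\xi\in W_{-n}\End(V)$ induces an element $\xi_n\in\End_n(B)$. Let $\bG$ be the group of automorphisms of $(V,W_\bullet)$ which act on $B$ through $\Sp(H)$.

Let $\check{D}$ be the set of decreasing filtrations $F$ of $V_\CC$ which induce on $H_\CC$ a filtration $0=F^1\subset F^0\subset F^{-1}=H_\CC$ with $F^0$ Lagrangian, and on $B_\CC$ its tensor powers. A \textbf{splitting} of $F$ is an isomorphism $\rho:V_\CC\to B_\CC$ which respects $W_\bullet$ and $F$ and induces the identity on $\Gr^W$. Splittings exist, so $\check{D}$ is a single $\bG(\CC)$-orbit in a flag variety. The spaces $F^p\cap W_n$ form vector bundles on $\check{D}$. Hence, Zariski locally, $\rho$ can be chosen to depend algebraically on $F$.

We call $(F,F')\in\check{D}\times\check{D}$ \textbf{transverse} if $H_\CC=E\oplus E'$, where $E:=F'^0H_\CC$ and $E':=F^0H_\CC$. This is a Zariski open condition. We give $E$ the type $(-1,0)$ and $E'$ the type $(0,-1)$, so that $B_\CC$ and $\End(B_\CC)$ are bigraded. Choose bases $e_j$ of $E$ and $e'_j$ of $E'$ with $\langle e_j,e'_k\rangle=\delta_{jk}$. For $X\in\End_2(B_\CC)$, let $c^l_{njk}(X)$ be the coefficient of the word $e_ne_je'_k$ in $X(e_l)$. Put
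$$\kappa(X):=\sum_{l,j}c^l_{ljj}(X),\qquad \nu(X):=\sum_{l,n}c^l_{nln}(X)-\frac1g\kappa(X).$$
Both are contractions of a tensor in $E^*\otimes E\otimes E\otimes E^*$. They are therefore independent of the bases, and they depend only on the component of $X$ of type $(-1,-1)$.

Let $\rho$ and $\rho'$ be splittings of $F$ and $F'$. Write
$$\sigma:=\rho'\rho^{-1}=1+\sigma_1+\sigma_2+\sigma_3,\qquad \sigma_n\in\End_n(B_\CC).$$
The next lemma isolates the first term of Deligne's invariant of a real mixed Hodge structure \cite{De}.

\begin{lemma}\label{Phi}
Let $(F,F')$ be transverse. The splittings can be chosen so that $\sigma_1=0$. The numbers
$$\Phi_\kappa(F,F'):=\kappa(\sigma_2),\qquad \Phi_\nu(F,F'):=\nu(\sigma_2)$$
are the same for all such choices. They are regular functions on the set of transverse pairs, invariant under the diagonal action of $\bG(\CC)$. For $\xi,\xi'\in W_{-2}\End(V_\CC)$, we have
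\begin{equation}\label{shift}
\Phi_\nu(e^{\xi}F,e^{\xi'}F')=\Phi_\nu(F,F')+\nu(\xi_2)-\nu(\xi'_2).
\end{equation}
\end{lemma}

\begin{proof}
The other splittings are $(1+v)\rho$ and $(1+v')\rho'$, where $v\in F^0\End(B_\CC)$ and $v'\in F'^0\End(B_\CC)$ strictly raise degrees. This change replaces $\sigma_1$ by $\sigma_1+v'_1-v_1$. If $p+q=-1$, exactly one of $p,q$ is nonnegative, so $\End_1(B_\CC)=F^0\oplus F'^0$. Hence we can arrange $\sigma_1=0$, and we can do so algebraically in $(F,F')$. A change which preserves this condition has $v_1=v_1'=0$, and it adds $v'_2-v_2$ to $\sigma_2$. Neither $v_2$ nor $v'_2$ has a component of type $(-1,-1)$. Thus the functions are well defined and regular. Invariance follows by transport of structure. For \eqref{shift}, use the splittings $\rho e^{-\xi}$ and $\rho' e^{-\xi'}$.
\end{proof}

\section{Arakelov invariants and the fundamental group}\label{invariants}

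\subsection{The Green function and the Zhang-Kawazumi invariant}
Let $x\neq y$ be points of $C$. Let
$$V(x,y):=\QQ[\pi_1(C\setminus\{y\},x)]/J^4,$$
where $J$ is the augmentation ideal. Put $W_{-n}:=J^n$ and $H:=H_1(C,\QQ)$, with the intersection form. The group is free with abelianization $H_1(C,\mathbb{Z})$, so $\Gr^WV(x,y)=B$.

By Hain \cite{H}, $V(x,y)$ carries a mixed Hodge structure with this weight filtration, whose graded pieces are the Hodge structures $H^{\otimes n}$. Its dual consists of homotopy invariant iterated integrals of smooth forms with logarithmic poles at $y$. Such an integral lies in $F^p$ if each of its terms contains at least $p$ forms of type $(1,0)$.

As $(C,x,y)$ moves in an algebraic family, the spaces $V(x,y)$ form an admissible graded-polarizable variation of integral mixed Hodge structures. Indeed, by Beilinson's description \cite[\S 3]{DG}, they come from relative cohomology groups of $(C\setminus\{y\})^3$. The monodromy acts by algebra automorphisms lying in $\bG$.

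\begin{thm}\label{formulas}
Let $F$ be the Hodge filtration of $V(x,y)$. Then
$$\Phi_\kappa(F,\ol{F})=\frac{ig^2}{\pi}\,g_C(x,y),\qquad \Phi_\nu(F,\ol{F})=-\frac{i}{4}\,\varphi(C).$$
\end{thm}

\begin{proof}
Let $e_j,\ol{e}_j$ be the basis of $H_\CC$ dual to $\psi_j,\ol{\psi}_j$. The $e_j$ span $E$. Riemann's bilinear relations give $\theta=-2i\sum_j[e_j,\ol{e}_j]$, so $\ol{e}_j=\frac{i}{2}e'_j$.

We first construct a splitting of $F$. The $H$-valued form $\omega_1:=\sum_j(\psi_je_j+\ol{\psi}_j\ol{e}_j)$ is real, and $\omega_1\wedge\omega_1=\sum_{j,k}\psi_j\wedge\ol{\psi}_k\,[e_j,\ol{e}_k]$. Normalize the functions in \eqref{ujk} by $u_{jk}(x)=0$. Then $\ol{u}_{jk}=u_{kj}$ and $\sum_ju_{jj}=0$. Put
$$u_0:=\frac{2}{\pi}\bigl(g_C(x,y)-g_C(\cdot,y)\bigr),\qquad u:=\sum_{j,k}(u_{jk}+\delta_{jk}u_0)[e_j,\ol{e}_k].$$
On $C\setminus\{y\}$, we have $\partial\ol{\partial}u=\omega_1\wedge\omega_1$, $\ol{u}=-u$ and $u(x)=0$. Let $\omega_2:=\partial u$. This form has a logarithmic pole at $y$, its coefficients have type $(-1,-1)$, and $d\omega_2+\omega_1\wedge\omega_1=0$.

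Since $H^1(C,\Omega^1_C(y))=0$, there is a smooth section $\omega_3$ of $\Omega_C^1(y)$, with coefficients of type $(-1,-2)$, such that
$$d\omega_3+\omega_1\wedge\omega_2+\omega_2\wedge\omega_1=0$$
on $C\setminus\{y\}$. After adding a holomorphic form, we can assume $\int_C\omega_3\wedge\ol{\psi}_l=0$ for all $l$. These integrals converge because $1/|z|$ is locally integrable.

The $B_\CC$-valued form $\omega:=\omega_1+\omega_2+\omega_3$ satisfies $d\omega+\omega\wedge\omega=0$. Its transport
$$T_\omega(\gamma):=1+\int_\gamma\omega+\int_\gamma\omega\omega+\int_\gamma\omega\omega\omega$$
defines an algebra isomorphism $\rho:V(x,y)_\CC\to B_\CC$ inducing the identity on $\Gr^W$. Each term in a component of $T_\omega$ of type $(-p,*)$ contains exactly $p$ forms of type $(1,0)$. Hence $\rho$ maps each $F^p$ into $F^p$, and onto it by dimension. So $\rho$ is a splitting of $F$. By conjugation, $T_{\ol{\omega}}$ defines a splitting $\rho'$ of $\ol{F}$.

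We now compute $\sigma=\rho'\rho^{-1}$. It is an algebra automorphism of $B_\CC$, and the flat forms $\sigma\omega$ and $\ol{\omega}$ have the same transport along loops at $x$. So for a path $\gamma$ starting at $x$, the element $\Gamma:=T_{\ol{\omega}}(\gamma)^{-1}T_{\sigma\omega}(\gamma)$ depends only on the end point. This gives a smooth function $\Gamma=1+\Gamma_1+\Gamma_2+\Gamma_3$ on $C\setminus\{y\}$ with
$$\Gamma(x)=1,\qquad \Gamma\cdot\sigma\omega=\ol{\omega}\cdot\Gamma+d\Gamma.$$
In degree $1$, this gives $\Gamma_1=0$. In degree $2$, since $\omega_2-\ol{\omega}_2=du$, it gives $\sigma_1\omega_1=d(\Gamma_2-u)$. The periods of $\omega_1$ span $H$, and $\sigma_1$ is a derivation, so $\sigma_1=0$ and $\Gamma_2=u$. In degree $3$, we get
$$\sigma_2\omega_1=[\omega_1,u]+\ol{\omega}_3-\omega_3+d\Gamma_3.$$
Near $y$, it follows that $d\Gamma_3=O(1/|z|)$ and $\Gamma_3=O(|\log|z||)$. Hence $\int_Cd\Gamma_3\wedge\ol{\psi}_l=0$ by Stokes' theorem. Wedging with $\frac{i}{2}\ol{\psi}_l$ and integrating, we obtain
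$$\sigma_2(e_l)=\sum_{n,j,k}\Bigl(\frac{i}{2}\int_C(u_{jk}+\delta_{jk}u_0)\,\psi_n\wedge\ol{\psi}_l\Bigr)[e_n,[e_j,\ol{e}_k]].$$
Therefore $c^l_{njk}(\sigma_2)$ is $\frac{i}{2}$ times the number in parentheses. Since $\sum_j u_{jj}=0$,
$$\kappa(\sigma_2)=\frac{i}{2}\,g^2\int_Cu_0\mu=\frac{ig^2}{\pi}g_C(x,y).$$
In $\nu(\sigma_2)$, the terms containing $u_0$ cancel. By \eqref{ujk} and $\sum_j u_{jj}=0$, what remains is
\[
\nu(\sigma_2)=-\frac14\sum_{l,n}\int_Cu_{ln}\,\psi_n\wedge\ol{\psi}_l=-\frac14\sum_{l,n}\int_Cu_{ln}\,\partial\ol{\partial}\,\ol{u}_{ln}=-\frac{i}{4}\varphi(C).\qedhere
\]
\end{proof}

\subsection{The delta invariant}
Let $\mc{K}$ be the relative canonical bundle of $\mc{C}\to S$, with the Arakelov metric. Let $\lambda$ be the determinant of the Hodge bundle, with the metric
$$\|\varpi_1\wedge\dots\wedge\varpi_g\|^2=\det\Bigl(\frac{i}{2}\int_C\varpi_j\wedge\ol{\varpi}_k\Bigr).$$
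Mumford's isomorphism is an algebraic isomorphism $M$ from $\lambda^{\otimes 12}$ to the Deligne pairing $\langle\mc{K},\mc{K}\rangle$. By Faltings \cite{F} and Moret-Bailly \cite{MB}, there is a constant $c$ depending only on $g$ such that
\begin{equation}\label{Noether}
\delta=\log\|M(\varpi^{\otimes 12})\|-12\log\|\varpi\|+c
\end{equation}
for any local generator $\varpi$ of $\lambda$.

\begin{lemma}\label{delta}
Every point of $S$ has an affine \'etale neighbourhood on which there are a basis $\varpi_1,\dots,\varpi_g$ of the Hodge bundle, disjoint sections $x_1,x_2,\dots,x_\ell$ of $\mc{C}$, integers $n_{jk}$ and a nowhere vanishing regular function $f$, such that
$$\delta=-6\log\|\varpi_1\wedge\dots\wedge\varpi_g\|^2+\sum_{j<k}n_{jk}\,g_C(x_j,x_k)+\log|f|+c.$$
\end{lemma}

\begin{proof}
The canonical system has no base points. So, \'etale locally, there are sections $\eta,\zeta$ of $\mc{K}$ whose zeros are simple and are given by pairwise disjoint sections of $\mc{C}$, and there is one more section $y$ disjoint from these. Take all these sections as the $x_j$. Let $\mc{R}$ be the additive group generated by the functions $g_C(x_j,x_k)$ with $j\neq k$, and the functions $\log|f|$ with $f$ a unit. The section $M(\varpi^{\otimes 12})$ is a unit times $\langle\eta,\zeta\rangle$. By \eqref{Noether}, it suffices to show that $\log\|\langle\eta,\zeta\rangle\|\in\mc{R}$.

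On each fiber, $\log\|\eta\|=g_C(\dv\eta,\cdot)+c_\eta$ with $c_\eta:=\int_C\log\|\eta\|\mu$, and similarly for $\zeta$. By the definition of the metric on the Deligne pairing,
\begin{align*}
\log\|\langle\eta,\zeta\rangle\|&=\log\|\eta\|(\dv\zeta)+(2g-2)\int_C\log\|\zeta\|\mu\\
&=g_C(\dv\eta,\dv\zeta)+(2g-2)(c_\eta+c_\zeta).
\end{align*}
Let $r:=\eta/\zeta$, so that $\log|r|=g_C(\dv r,\cdot)+c_\eta-c_\zeta$. Evaluating at $y$ shows $c_\eta-c_\zeta\in\mc{R}$. Let $x$ be a zero of $\eta$. Then $r$ is a coordinate at $x$, and the definition of the Arakelov metric gives
$$\log\|dr\|(x)=g_C(\dv r-x,x)+c_\eta-c_\zeta\in\mc{R}.$$
Hence $c_\zeta=\log|(\zeta/dr)(x)|+\log\|dr\|(x)-g_C(\dv\zeta,x)$ lies in $\mc{R}$, and so does $c_\eta$.
\end{proof}

\section{Derivatives along the algebraic monodromy group}\label{derivatives}

In this section, $\EE$ is an admissible graded-polarizable variation of integral mixed Hodge structures on a smooth irreducible quasiprojective variety $Z$, with base point $z_0$. Let $\bM$ be the identity component of the Zariski closure of its monodromy group, and let $\mf{m}$ be the Lie algebra of $\bM$.

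Give the flat bundle of $\EE$ its canonical algebraic structure. In the variety of pairs consisting of a point $z\in Z$ and an isomorphism $p:\EE_{\CC,z}\to\EE_{\CC,z_0}$, let $\Sigma$ be the flat leaf formed by the parallel transports. Its Zariski closure $\mc{P}$ is the \textbf{period torsor} \cite[\S\S 1.2, 2.4]{BT}. It is a principal bundle over $Z$ with an algebraic flat connection, and the identity component of its structure group is $\bM$.

For $\xi\in\mf{m}_\CC$, let $\xi^\#$ be the vector field of the flow $p\mapsto e^{t\xi}p$. Let $\Omega$ be the connection form. It is an algebraic $\mf{m}_\CC$-valued $1$-form, its kernel is tangent to the leaves, and
\begin{equation}\label{MC}
\Omega(\xi^\#)=\xi,\qquad d\Omega(v,w)=[\Omega(v),\Omega(w)].
\end{equation}
We use the Ax-Schanuel theorem in the following form.

\begin{thm}[{\cite[Theorem 1.1]{BT}}]\label{AS}
Let $Y$ be an irreducible algebraic subvariety of $\mc{P}$. Let $U$ be an irreducible analytic component of $Y\cap\Sigma$ whose projection is Zariski dense in $Z$. Then $\dim Y-\dim U\geq\dim\bM$.
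\end{thm}

By an \textbf{arc} we mean the image of a real analytic embedding of an open interval. By the identity theorem, the Zariski closure of an arc is irreducible, and every subarc is Zariski dense in it. In the next proof, the step showing that certain coefficients are constant follows Ax \cite{Ax} and Bl\'azquez-Sanz-Casale-Freitag-Nagloo \cite{BCFN}.

\begin{thm}\label{vertical}
Let $A\subset\Sigma$ be an arc whose projection is Zariski dense in $Z$. Let $\alpha$ be a closed rational $1$-form on $\mc{P}$ which is regular along $A$. Suppose that $\alpha_p$ vanishes on $T_p\Sigma$ for all $p\in A$. Then
$$\alpha_p(\xi^\#)=0\qquad\text{for all } p\in A \text{ and }\xi\in[\mf{m}_\CC,\mf{m}_\CC].$$
If $\alpha$ is the differential of a rational function, this holds for all $\xi\in\mf{m}_\CC$.
\end{thm}

\begin{proof}
Let $Y$ be the Zariski closure of $A$, and let $r$ be the generic rank of $\Omega$ on $Y$. Let $U$ be a component of $Y\cap\Sigma$ containing a subarc of $A$. It meets the smooth locus of $Y$. Near a general point of $U$, a flat trivialization of $\mc{P}$ gives a holomorphic map $Y\to\bM(\CC)$ of generic rank $r$ which has $U$ as a fiber. Hence $\dim U\geq\dim Y-r$. By Theorem \ref{AS}, $r=\dim\bM$.

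So there is a smooth dense Zariski open subset $Y^\circ\subset Y$ along which $\alpha$ is regular and $\Omega:T_pY^\circ\to\mf{m}_\CC$ is surjective. It contains a subarc $A^\circ$ of $A$. Define an algebraic map $\chi$ from the regular locus of $\alpha$ to $\mf{m}_\CC^*$ by $\chi(p)(\xi):=\alpha_p(\xi^\#)$. By assumption, $\alpha_p=\chi(p)\circ\Omega_p$ for $p\in A$. By Zariski density, the same holds for $p\in Y^\circ$. We restrict this identity to $Y^\circ$ and differentiate it. By \eqref{MC}, all $v,w\in T_pY^\circ$ satisfy
\begin{equation}\label{dalpha}
0=d\chi(v)(\Omega(w))-d\chi(w)(\Omega(v))+\chi(p)([\Omega(v),\Omega(w)]).
\end{equation}
Take $v$ tangent to $A^\circ$. Then $\Omega(v)=0$, while $\Omega(w)$ is arbitrary, so $d\chi(v)=0$. Thus $\chi$ is constant on $A^\circ$, and hence on $Y$ wherever it is defined. Now \eqref{dalpha} says that this constant vanishes on $[\mf{m}_\CC,\mf{m}_\CC]$.

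Suppose $\alpha=dR$ with $R$ rational. Then $R$ is constant on $A$, hence on $Y$. So $\chi\circ\Omega$ vanishes on $TY^\circ$, and the constant is zero.
\end{proof}

\section{Critical arcs and dichotomy}\label{dichotomy}

We begin the proof of Theorem \ref{main Nash}. The variety $S$ is covered by finitely many \'etale neighbourhoods as in Lemma \ref{delta}, and the preimage of $N$ in each of them is a Nash submanifold. We can therefore assume that $S$ is irreducible and is one of these neighbourhoods. Let $\VV$ be the variation $\bigoplus_{j<k}V(x_j,x_k)$ if $a\neq 0$, and the variation $V(x_1,x_2)$ if $a=0$.

\begin{lemma}\label{arc}
If Theorem \ref{main Nash} fails, there is an arc $A_0$ of critical points of $h|_N$ on which $m$ is not constant.
\end{lemma}

\begin{proof}
Cover $S$ by finitely many simply connected semialgebraic open sets. On each of them, the flat sections of $\VV$ are definable in the o-minimal structure $\RR_{an,\exp}$, as sections of the algebraic vector bundle of $\VV$ (\cite{BM}, see \cite[\S 2.1]{BT}). The Hodge subbundles are algebraic. By Lemma \ref{Phi}, Theorem \ref{formulas} and Lemma \ref{delta}, the function $h$ is real analytic and definable. So the critical set of $h|_N$ is definable. By analytic cell decomposition \cite{DM}, it is a finite union of connected real analytic submanifolds. If its image under $m$ is infinite, then $m$ is nonconstant on one of them.
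\end{proof}

From now on we assume that such an arc exists, and we seek a contradiction. Let $\ol{S}$ be the complex conjugate variety of $S$, which has the same underlying set. The conjugate family of curves gives a variation $\ol{\VV}$ on $\ol{S}$, with the same local system as $\VV$ and with Hodge filtration $\ol{F}$. Let $Z$ be the smooth locus of the Zariski closure of $\{(s,s):s\in A_0\}$ in $S\times\ol{S}$. Let $\EE$ be the direct sum of the pullbacks of $\VV$ and $\ol{\VV}$ to $Z$.

The variety $Z$ is stable under the antiholomorphic involution $(s,s')\mapsto(s',s)$. Hence $Z_\RR:=\{s:(s,s)\in Z\}$ is a Nash manifold of real dimension $\dim Z$, and its tangent spaces span those of $Z$ over $\CC$. The points of $N\cap Z_\RR$ which are not in its interior relative to $Z_\RR$ form a semialgebraic set of dimension less than $\dim Z$. This set is not Zariski dense in $Z$. So after shrinking $A_0$, we can assume that $A_0\subset Z_\RR$, and that $N$ contains a neighbourhood of $A_0$ in $Z_\RR$. Every point of $A_0$ is then a critical point of $h|_{Z_\RR}$.

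Fix $s_0\in A_0$, and use the notation of Section \ref{derivatives} with $z_0:=(s_0,s_0)$. Let $\tau$ be the flat section of $\mc{P}$ near $z_0$ through the identity $p_0$. After shrinking $A_0$ again, $A:=\{\tau(s,s):s\in A_0\}$ is an arc in $\Sigma$.

A point $p\in\mc{P}$ over $(s,s')$ is a pair of isomorphisms from $\VV_{\CC,s}$ and $\VV_{\CC,s'}$ to $\VV_{\CC,s_0}$. They carry $F_s$ and $\ol{F}_{s'}$ to filtrations $F(p)$ and $F'(p)$. For each summand $V(x_j,x_k)$, this gives an algebraic map $\mc{P}\to\check{D}\times\check{D}$. By Poincar\'e duality, we regard the $\varpi_j$ as a basis of $F^0H_\CC$, and we define a regular function on $\mc{P}$ by
$$Q(p):=\det\bigl(\langle p\,\varpi_j(s),\,p\,\ol{\varpi}_k(s')\rangle\bigr).$$
It is nonzero exactly when $(F(p),F'(p))$ is transverse. By Theorem \ref{formulas} and Lemma \ref{delta}, there is a linear combination $R(p)$ of the values of $\Phi_\kappa$ and $\Phi_\nu$ on the summands of $(F(p),F'(p))$ such that the multivalued function
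$$\widetilde{h}(p):=-6a\log Q(p)+R(p)+\frac{a}{2}\bigl(\log f(s)+\log\ol{f(s')}\bigr)$$
satisfies $\widetilde{h}(\tau(s,s))=h(s)+\text{constant}$ for $s\in Z_\RR$ near $s_0$. Here we use that the two components of $\tau(s,s)$ are the same real isomorphism.

The form $\alpha:=d\widetilde{h}$ is closed, rational and regular along $A$. Since $h|_{Z_\RR}$ is critical along $A_0$, the form $\alpha$ vanishes on $T_p\Sigma$ for $p\in A$. Theorem \ref{vertical} therefore leaves us with the following.

\medskip
\paragraph{\textbf{Dichotomy}}
One of the following holds:
\begin{enumerate}
\item We have $a\neq 0$, and $\alpha_{p_0}(\xi^\#)=0$ for all $\xi\in[\mf{m}_\CC,\mf{m}_\CC]$.
\item We have $a=0$, the function $\widetilde{h}$ is a nonzero multiple of $\Phi_\nu(F(p),F'(p))$, and $\alpha_{p_0}(\xi^\#)=0$ for all $\xi\in\mf{m}_\CC$.
\end{enumerate}

\section{Proof of case (1)}\label{case 1}

Let $K:=H\oplus H$ be the sum of the first homology groups of the curve over $s_0$ and of its conjugate. It is a polarized Hodge structure of weight $-1$, with $F^0K_\CC=F^0H_\CC\oplus\ol{F^0H_\CC}$. The group $\bM$ acts on $K$ and preserves the polarization.

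\begin{lemma}\label{commutator}
There is $\xi\in[\mf{m}_\CC,\mf{m}_\CC]\cap F^0\mf{m}_\CC$ with $\tr(\xi\,|\,F^0K_\CC)\neq 0$.
\end{lemma}

\begin{proof}
By Lemma \ref{monodromy}, the map $\mf{m}\to\End(K)$ is a morphism of mixed Hodge structures. Its image $\mf{k}$ has types among $(1,-1)$, $(0,0)$ and $(-1,1)$. Suppose $\mf{k}^{1,-1}=0$. Then $\mf{k}$ has type $(0,0)$, so $\bM(\CC)$ fixes $F^0K_\CC$. By Lemma \ref{monodromy}, the period map of $K$ is then constant on $Z$. By Torelli's theorem, $m$ is constant on $A_0$, which is false.

So there is a nonzero $X\in\mf{k}^{1,-1}$. By strictness, we can lift $X$ to $F^1\mf{m}_\CC$ and $\ol{X}$ to $F^{-1}\mf{m}_\CC$. Let $\xi$ be the commutator of the lifts. The map $X$ kills $F^0K_\CC$, has image in $F^0K_\CC$, and is adjoint to $\ol{X}$ for the Hodge metric. Hence $\tr(\xi\,|\,F^0K_\CC)=\tr(XX^*)>0$.
\end{proof}

\begin{thm}
Theorem \ref{main Nash} holds when $a\neq 0$.
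\end{thm}

\begin{proof}
Let $\xi$ be as in Lemma \ref{commutator}. Along the path $e^{t\xi}p_0$, the point of $Z$ and the filtrations $F(p)$ and $F'(p)$ are constant. So the last two terms of $\widetilde{h}$ are constant. On the other hand, $Q(e^{t\xi}p_0)=\exp(t\tr(\xi\,|\,F^0K_\CC))\,Q(p_0)$. Therefore
$$\alpha_{p_0}(\xi^\#)=-6a\tr(\xi\,|\,F^0K_\CC)\neq 0,$$
which contradicts case (1) of the dichotomy.
\end{proof}

\section{Proof of case (2)}\label{case 2}

There is no logarithmic term in this case, and the information comes from the unipotent radical $\bU$ of $\bM$. Let $\mf{u}$ be its Lie algebra. We have $\bM\subset\bG\times\bG$, and we write elements of $\mf{m}_\CC$ as pairs. Let $\nu$ be the functional attached to the Hodge decomposition $H_\CC=E\oplus E'$ at $s_0$. By \eqref{shift}, case (2) of the dichotomy implies
\begin{equation}\label{key}
\nu(\xi_2)=\nu(\xi'_2)\qquad\text{for all }(\xi,\xi')\in W_{-2}\mf{m}_\CC.
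\end{equation}

\begin{lemma}\label{bounded}
The function $(s,s')\mapsto\varphi(s)+\varphi(s')$ is constant on $Z$.
\end{lemma}

\begin{proof}
Let $O$ be the $\bU(\CC)$-orbit of the Hodge filtration of $\EE$ at $z_0$. By Lemma \ref{monodromy}, the period map of $\EE$ takes values in $D=\bM(\RR)^+O$. By Theorem \ref{formulas}, it suffices to show that
$$\Psi(F,F'):=\Phi_\nu(F,\ol{F})+\Phi_\nu(\ol{F'},F')$$
is constant on $D$. By Lemma \ref{Phi}, $\Psi$ is invariant under $\bM(\RR)$. So we only need to show that it is constant on the connected manifold $O$.

At every point of $O$, the Hodge structure $\Gr^W_{-1}\mf{u}$ has weight $-1$, so
$$\mf{u}_\CC=\mf{u}_\RR+F^0\mf{u}_\CC+W_{-2}\mf{m}_\CC.$$
The first summand preserves $\Psi$, and the second fixes the point. All points of $O$ induce the same filtrations on $H_\CC$. Hence, by \eqref{shift}, the derivative of $\Psi$ along the real flow of $(\xi,\xi')\in W_{-2}\mf{m}_\CC$ is
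$$\nu(\xi_2)-\nu(\ol{\xi_2})+\nu(\ol{\xi'_2})-\nu(\xi'_2).$$
This is zero by \eqref{key}, applied to $(\xi,\xi')$ and to its conjugate.
\end{proof}

We next recall the Johnson homomorphism. For $w=v_1\wedge v_2\wedge v_3$, let $D_w\in\End_1(B)$ be the derivation given on $H$ by
$$D_w(v):=\langle v,v_1\rangle[v_2,v_3]+\langle v,v_2\rangle[v_3,v_1]+\langle v,v_3\rangle[v_1,v_2].$$
It kills $\theta$. The map $w\mapsto D_w$ embeds $L:=\bigwedge^3H/(\theta\wedge H)$ into the space of degree one derivations of $B/(\theta)$ modulo inner derivations.

The group $\Mod_g$ acts on $\QQ[\pi_1(C,x)]/J^3$ by outer algebra automorphisms. By Johnson \cite{Jo} and Morita \cite{Mo1}, this action factors through a homomorphism
\begin{equation}\label{Johnson}
\Mod_g\to L\rtimes\Sp(H),
\end{equation}
where $w\in L$ acts by $1+D_w$. Let $\tilde{k}\in H^1(\Mod_g,L)$ be the class of the corresponding cocycle. For $g\geq 3$, the representation $L$ has an invariant symplectic form $\omega_L$, which polarizes it as a Hodge structure of weight $-1$. By Morita \cite{Mo2}, see also \cite[\S 5]{HR},
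\begin{equation}\label{Morita}
\omega_L(\tilde{k}\cup\tilde{k})\in H^2(\Mod_g,\QQ)\ \text{ is a nonzero multiple of } c_1(\lambda).
\end{equation}

\begin{lemma}\label{bracket}
Let $X,X'\in\End_1(B_\CC)$ be derivations preserving the ideal $(\theta)$. Then $\nu([X,X'])$ depends only on the induced derivations of $B_\CC/(\theta)$ modulo inner derivations. For $g\geq 3$, the resulting form $\nu([D_w,D_{w'}])$ on $L_\CC$ restricts on each $L^{p,q}\times L^{q,p}$ to a nonzero multiple of $\omega_L$.
\end{lemma}

\begin{proof}
If a map in $\End_2(B_\CC)$ sends $H_\CC$ into $(\theta)$, its coefficients have the form $c^l_{njk}=t_{ln}\delta_{jk}$. If it is $\ad(t)$ with $t\in H_\CC^{\otimes 2}$, they have the form $c^l_{njk}=-\delta_{ln}t_{jk}$. In both cases $\kappa=g\sum_{l,n}c^l_{nln}$, so $\nu=0$. Since the inner derivations form an ideal, the first assertion follows.

The four Hodge components of $L_\CC$ are $\bigwedge^3E$, $(\bigwedge^2E\otimes E')/E$, and their duals. They are irreducible under $\GL(E)$, and both forms are skew and $\GL(E)$-invariant. By Schur's lemma, it suffices to find a nonzero value for each of the two dual pairs. We list the terms of $[D_w,D_{w'}](e_l)$ that lie in $E\otimes E\otimes E'$. There are none for $l>3$.

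For $w=e_1\wedge e_2\wedge e_3$ and $w'=e'_1\wedge e'_2\wedge e'_3$, they are
$$e_1\mapsto [e_1,e_2]e'_2+[e_1,e_3]e'_3$$
and the cyclic permutations of this. So $\sum c^l_{nln}=-6$, $\kappa=6$, and $\nu=-6-6/g\neq 0$.

For $w=e_1\wedge e_2\wedge e'_3$ and $w'=e'_1\wedge e'_2\wedge e_3$, they are
\begin{gather*}
e_1\mapsto [e_2,e_1]e'_2-e_3e_1e'_3,\qquad e_2\mapsto [e_1,e_2]e'_1-e_3e_2e'_3,\\
e_3\mapsto -e_1e_3e'_1-e_2e_3e'_2.
\end{gather*}
So $\sum c^l_{nln}=-2$, $\kappa=-2$, and $\nu=-2+2/g\neq 0$.
\end{proof}

\begin{lemma}\label{class vanishes}
Suppose $g\geq 3$. The pullback of $\tilde{k}$ under $\pi_1(Z)\to\pi_1(S)\to\Mod_g$ is zero.
\end{lemma}

\begin{proof}
The monodromy of $\VV$ preserves the kernel of $V(x_1,x_2)\to\QQ[\pi_1(C,x_1)]/J^4$, whose associated graded is $(\theta)$. So for $(\xi,\xi')\in\mf{u}$, the maps $\xi_1$ and $\xi'_1$ are derivations of $B$ preserving $(\theta)$. By \eqref{Johnson}, their classes lie in $L$. We obtain a morphism of mixed Hodge structures $\mf{u}\to L\oplus L$, where the second copy of $L$ has the conjugate Hodge structure.

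Let $(w,w')$ be an element of pure type $(p,q)$ in the image of $\mf{u}_\CC$. This means that $w$ and $\ol{w'}$ both lie in $L^{p,q}$. Lift $(w,w')$ to $\mf{u}_\CC$. The commutator of the lift with its complex conjugate lies in $W_{-2}\mf{m}_\CC$. By \eqref{key} and Lemma \ref{bracket},
$$\omega_L(w,\ol{w})+\omega_L(\ol{w'},w')=0.$$
The Hermitian form $i^{p-q}\omega_L(v,\ol{v})$ is definite on $L^{p,q}$, so $w=w'=0$. Hence $\mf{u}\to L\oplus L$ is zero.

Consider the Zariski closure of the image of $\pi_1(Z)$ in $L\rtimes\Sp(H)$. Its identity component is a quotient of $\bM$ in which $\bU$ has trivial image. It is therefore reductive, and it has a fixed point in the affine space $L$. So the cocycle is a coboundary on $\pi_1(Z)$.
\end{proof}

\begin{thm}
Theorem \ref{main Nash} holds when $a=0$.
\end{thm}

\begin{proof}
The composition $Z\to S\to\mc{M}_g$ is not constant. Choose a smooth connected algebraic curve $T\to Z$ on which it is not constant. After replacing $T$ by a finite cover, the family of curves over $T$ extends to a stable family over the smooth completion $T^c$.

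Let $t$ be a coordinate at a point of $T^c$ over which the fiber is singular. By de Jong-Shokrieh \cite{dJS} and Wilms \cite{Wi2}, the ratio $\varphi(\mc{C}_t)/\log(1/|t|)$ tends, up to our normalizing factor, to Zhang's $\varphi$-invariant of the dual graph of this fiber. By Cinkir \cite{Ci}, that invariant is positive. But $\varphi$ is bounded on $T$, by Lemma \ref{bounded} and since $\varphi\geq 0$. Hence all fibers over $T^c$ are smooth.

For $g=2$, this is a contradiction because the coarse moduli space is affine. Let $g\geq 3$. By Lemma \ref{class vanishes}, $\tilde{k}$ vanishes on $\pi_1(T)$, and hence on its quotient $\pi_1(T^c)$. By \eqref{Morita}, $\lambda$ has degree zero on $T^c$. This is impossible, because $\lambda$ is ample on the moduli space of principally polarized abelian varieties, and $T^c$ maps nontrivially to that space by Torelli's theorem.
\end{proof}

\appendix
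\section{Algebraic monodromy groups}\label{appendix}

Let $\EE$, $Z$, $z_0$, $\bM$ and $\mf{m}$ be as in Section \ref{derivatives}. Let $\bU$ be the unipotent radical of $\bM$, with Lie algebra $\mf{u}$, and let $\bM(\RR)^+$ be the identity component of $\bM(\RR)$. Let $D$ be the $\bM(\RR)^+\bU(\CC)$-orbit of the Hodge filtration at $z_0$.

\begin{lemma}\label{monodromy}
We have $\mf{u}=W_{-1}\mf{m}$. The period map on the universal cover of $Z$ takes values in $D$. For every point of $D$, the Lie algebra $\mf{m}$ is a mixed Hodge substructure of $\End(\EE_{z_0})$.
\end{lemma}

\begin{proof}
The group $W_{-1}\bM$ is normal and unipotent. The quotient by it is the algebraic monodromy group of $\Gr^W\EE$, which is semisimple by a theorem of Deligne, see \cite{An}. This proves the first assertion. The second is proved in \cite[Appendix A]{Chi}.

By Andr\'e \cite[Theorem 1]{An}, $\bM$ is normal in the Mumford-Tate group at a Hodge generic point. This gives the third assertion at one point $F\in D$. For $\gamma\in\bM(\RR)^+\bU(\CC)$, the filtration induced on $\mf{m}_\CC$ by $\gamma F$ is the image under $\mathrm{Ad}(\gamma)$ of the one induced by $F$. Since $\mathrm{Ad}(\gamma)$ acts on $\Gr^W\mf{m}_\CC$ by a real automorphism, this filtration again defines a mixed Hodge structure.
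\end{proof}

\begin{thebibliography}{99}

\bibitem{Ak} H. Akrout, \emph{Singularit\'es topologiques des systoles g\'en\'eralis\'ees}, Topology 42 (2003), 291--308.

\bibitem{An} Y. Andr\'e, \emph{Mumford-Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992), 1--24.

\bibitem{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. 93 (1971), 252--268.

\bibitem{BM} B. Bakker and S. Mullane, \emph{Definable structures on flat bundles}, Bull. Lond. Math. Soc. 55 (2023).

\bibitem{BT} B. Bakker and J. Tsimerman, \emph{Functional transcendence of periods and the geometric Andr\'e-Grothendieck period conjecture}, arXiv:2208.05182.

\bibitem{BBM} K. Baune, J. Broedel and Y. Moeckli, \emph{Single-valued polylogarithms for higher genera}, arXiv:2606.17911.

\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax-Schanuel, I}, arXiv:2102.03384.

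\bibitem{BD} F. Brown and C. Dupont, \emph{Single-valued integration and double copy}, arXiv:1810.07682.

\bibitem{Che} C. Chen, \emph{Morse theory on moduli of curves}, arXiv:2307.16119.

\bibitem{Chi} K. C. T. Chiu, \emph{Ax-Schanuel for variations of mixed Hodge structures}, arXiv preprint, 2021.

\bibitem{Ci} Z. Cinkir, \emph{Zhang's conjecture and the effective Bogomolov conjecture over function fields}, Invent. Math. 183 (2011), 517--562.

\bibitem{De} P. Deligne, \emph{Structures de Hodge mixtes r\'eelles}, in Motives, Proc. Sympos. Pure Math. 55, Part 1, 1994, 509--514.

\bibitem{DG} P. Deligne and A. B. Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ecole Norm. Sup. 38 (2005), 1--56.

\bibitem{DM} L. van den Dries and C. Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. 85 (1994), 19--56.

\bibitem{F} G. Faltings, \emph{Calculus on arithmetic surfaces}, Ann. of Math. 119 (1984), 387--424.

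\bibitem{GK} Z. Gao and B. Klingler, \emph{The Ax-Schanuel conjecture for variations of mixed Hodge structures}, Math. Ann. 388 (2024).

\bibitem{Go} A. B. Goncharov, \emph{Hodge correlators}, J. Reine Angew. Math. 748 (2019), 1--138.

\bibitem{H} R. Hain, \emph{The geometry of the mixed Hodge structure on the fundamental group}, Proc. Sympos. Pure Math. 46, Part 2, 1987, 247--282.

\bibitem{HR} R. Hain and D. Reed, \emph{On the Arakelov geometry of moduli spaces of curves}, J. Differential Geom. 67 (2004), 195--228.

\bibitem{Jo} D. Johnson, \emph{An abelian quotient of the mapping class group $\mathcal{I}_g$}, Math. Ann. 249 (1980), 225--242.

\bibitem{dJ} R. de Jong, \emph{Second variation of Zhang's $\lambda$-invariant on the moduli space of curves}, Amer. J. Math. 135 (2013), 275--290.

\bibitem{dJS} R. de Jong and F. Shokrieh, \emph{Jumps in the height of the Ceresa cycle}, arXiv:2104.10060.

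\bibitem{Kal} V. Kalvin, \emph{Spectral determinants of the Bolza surface and the Klein quartic}, arXiv:2608.01611.

\bibitem{Kaw} N. Kawazumi, \emph{Johnson's homomorphisms and the Arakelov-Green function}, arXiv:0801.4218.

\bibitem{KKK} C. Klein, A. Kokotov and D. Korotkin, \emph{Extremal properties of the determinant of the Laplacian in the Bergman metric on the moduli space of genus two Riemann surfaces}, arXiv:math/0511217.

\bibitem{MB} L. Moret-Bailly, \emph{La formule de Noether pour les surfaces arithm\'etiques}, Invent. Math. 98 (1989), 491--498.

\bibitem{Mo1} S. Morita, \emph{The extension of Johnson's homomorphism from the Torelli group to the mapping class group}, Invent. Math. 111 (1993), 197--224.

\bibitem{Mo2} S. Morita, \emph{A linear representation of the mapping class group of orientable surfaces and characteristic classes of surface bundles}, in Topology and Teichm\"uller spaces, World Scientific, 1996, 159--186.

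\bibitem{Sa} P. Sarnak, \emph{Extremal geometries}, in Extremal Riemann surfaces, Contemp. Math. 201, 1997, 1--7.

\bibitem{Sch} P. Schmutz Schaller, \emph{Systoles and topological Morse functions for Riemann surfaces}, J. Differential Geom. 52 (1999), 407--452.

\bibitem{We} R. Wentworth, \emph{Precise constants in bosonization formulas on Riemann surfaces. I}, Comm. Math. Phys. 282 (2008), 339--355.

\bibitem{Wi1} R. Wilms, \emph{New explicit formulas for Faltings' delta-invariant}, Invent. Math. 209 (2017), 481--539.

\bibitem{Wi2} R. Wilms, \emph{Degeneration of Riemann theta functions and of the Zhang-Kawazumi invariant with applications to a uniform Bogomolov conjecture}, arXiv:2101.04024.

\bibitem{Wi3} R. Wilms, \emph{A uniform lower bound for the Zhang-Kawazumi invariant and applications to the Bogomolov conjecture}, arXiv:2609.35736.

\bibitem{Z} S.-W. Zhang, \emph{Gross-Schoen cycles and dualising sheaves}, Invent. Math. 179 (2010), 1--73.

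\end{thebibliography}

\end{document}
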